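\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm, enumerate}

\theoremstyle{plain}
   \newtheorem{teo}{Theorem}
   \newtheorem{coro}[teo]{Corollary}
   \newtheorem{lema}[teo]{Lemma}
\theoremstyle{remark}
   \newtheorem{afirmacion}{Claim}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Mixed weak estimates for positive operators]{Mixed weak estimates of Sawyer type for positive operators and the dominated ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B25, 47A35, 47B65}

\keywords{Mixed inequalities, maximal operators, $A_1$ weights, positive operators, ergodic theorems}

\begin{abstract}
Let $T$ be an arbitrary positive operator on a $\sigma$-finite measure space and let $M_T$ be its ergodic maximal operator. If the weights $u,v$ satisfy the $A_1$ conditions $M_{T^*}u\leq Ku$ and $M_Tv\leq Kv$, we prove that
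\[uv\left(\left\{\frac{M_T(fv)}{v}>t\right\}\right)\leq C_K\int\left(\frac{|f|}{t}\right)^{r}uv,\qquad r=C_0K\log(2K),\]
and that the order $K\log K$ is optimal, even for symmetric sub-Markov operators. Hence every positive operator that is Ces\`aro bounded on $L^1$ and on $L^\infty$ satisfies the dominated and the pointwise ergodic theorems in $L^p$ for all large $p$.

For a prescribed $p<\infty$ both theorems can fail: Akcoglu's theorem does not extend from positive contractions to positive power bounded operators. The same construction gives positive bounded analytic semigroups on $\ell^p$, $p\neq2$, without maximal regularity.
\end{abstract}

\maketitle

\section*{Introduction}

In 1985 E. Sawyer \cite{Sawyer} showed that any two $A_1$ weights $u,v$ on the real line satisfy
\begin{equation}\label{sawyer}
uv\left(\left\{\frac{M(fv)}{v}>t\right\}\right)\leq \frac{C}{t}\int|f|\,uv,\qquad t>0,
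\end{equation}
where $M$ is the Hardy--Littlewood maximal operator. His aim was Muckenhoupt's theorem. Since $f\mapsto M(fv)/v$ is bounded on $L^\infty$, interpolation with \eqref{sawyer} shows that $M$ is bounded on $L^p(uv^{1-p})$, and every $A_p$ weight has this form.

Cruz-Uribe, Martell and P\'erez \cite{CMP} extended \eqref{sawyer} to $\R^n$ and to Calder\'on--Zygmund operators, and Li, Ombrosi and P\'erez \cite{LOP} weakened the hypothesis on $v$ to $A_\infty$. Berra \cite{Berra} brought Young functions into the problem. For $\Phi(t)=t^r(1+\log^+t)^\delta$ and $u,v^r\in A_1$ he proved a mixed estimate for the Orlicz maximal operator $M_\Phi$, with a modular integral on the right-hand side, and he observed that for $\Phi(t)=t^r$ Sawyer's interpolation then yields the weighted $L^p$ bounds for $p>r$. Later developments include \cite{Berra2,ORR,ABP}.

The proofs of \eqref{sawyer} rely on the geometry of cubes and on the reverse H\"older inequality. The statement involves only a family of averages and two weights which these averages increase by a bounded factor. We therefore ask how much of it follows from these hypotheses alone.

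Let $T$ be a positive operator on a $\sigma$-finite measure space $(X,\mu)$ and put
\[\mathcal A_n=\frac1n\sum_{i=0}^{n-1}T^i,\qquad M_Tf=\sup_{n\geq1}\mathcal A_n|f|.\]
We write $v\in A_1(T)$ if $0<v<\infty$ and $M_Tv\leq Kv$ almost everywhere for some constant $K$. For $u\in A_1(T^*)$ and $v\in A_1(T)$ we denote the least constants by $[u]$ and $[v]$; both are at least $1$. If $T$ is the convolution with the Poisson kernel of height $\varepsilon$, letting $\varepsilon\to0$ recovers $M$ and the class $A_1$ up to constants. The question is for which Young functions $\Phi$ we have
\begin{equation}\label{mixed}
uv\left(\left\{\frac{M_T(fv)}{v}>t\right\}\right)\leq C\int_X\Phi\left(\frac{|f|}{t}\right)uv\,d\mu,\qquad t>0.
\end{equation}

This is also an old question of ergodic theory. The hypotheses say exactly that $f\mapsto T(fv)/v$ is Ces\`aro bounded on $L^1(uv)$ and on $L^\infty$, that is, that its averages are uniformly bounded on both spaces. When $[u]=[v]=1$, the Hopf--Dunford--Schwartz theorem gives \eqref{mixed} with $\Phi(t)=t$. Derriennic and Lin \cite{DL} showed that the pointwise ergodic theorem in $L^1$ can fail for positive operators that are only power bounded, although positive results survive for bounded functions (see also \cite{Krengel}). As far as we know, \eqref{mixed} was not known in this generality for any finite-valued $\Phi$. Our main result is that a power always works.

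\begin{teo}\label{teo_main}
There is an absolute constant $C_0$ with the following property. Let $T$ be a positive operator, $u\in A_1(T^*)$, $v\in A_1(T)$ and
\[r\geq C_0[v]\log(2[u][v]).\]
Then for every measurable $f$ and every $t>0$
\[uv\left(\left\{\frac{M_T(fv)}{v}>t\right\}\right)\leq \left(C_0[v]^2\right)^{r-1}\int_X\left(\frac{|f|}{t}\right)^{r}uv\,d\mu.\]
\end{teo}

Sawyer's interpolation argument now applies to every positive operator.

\begin{coro}\label{coro_ergodic}
Under the same hypotheses, let $C_0[v]\log(2[u][v])<p<\infty$. Then $M_T$ is bounded on $L^p(uv^{1-p})$, and $\mathcal A_nf$ converges almost everywhere for every $f$ in this space. In particular, a positive operator that is Ces\`aro bounded on $L^1$ and on $L^\infty$ satisfies the dominated and the pointwise ergodic theorems in $L^p$ for all sufficiently large $p<\infty$.
\end{coro}

In contrast with the Euclidean case, the exponent has to grow with the constants of the weights.

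\begin{teo}\label{teo_sharp}
Let $K_1,K_\infty\geq5$ and $r_0=(K_\infty-2)\log\frac{K_1-2}{2}$. On a countable set with counting measure there exist a symmetric matrix $T$, with nonnegative entries and row sums at most $1$, and weights satisfying $T^nu\leq K_1u$ and $T^nv\leq K_\infty v$ for all $n$, such that \eqref{mixed} forces $\Phi(t)\geq c\,t^{r_0}$ for some $c>0$ and all large $t$.
\end{teo}

Thus, if $[u],[v]\leq K$, the critical exponent is of order $K\log K$ as $K\to\infty$. More precisely, Theorems~\ref{teo_main} and~\ref{teo_sharp} match up to an absolute factor whenever $K_1\geq K_\infty\geq5$. When $K_1$ is much smaller than $K_\infty$ they may differ by a factor $\log K_\infty$, and we do not close this gap.

The analogue of Muckenhoupt's theorem for a fixed $1<p<\infty$ would say that a positive operator that is Ces\`aro bounded on $L^p$ satisfies the dominated ergodic theorem in $L^p$. Akcoglu \cite{Akcoglu} proved this for positive contractions, and Mart\'in-Reyes and de la Torre \cite{MRT} proved it, by means of weights, for invertible operators with positive inverse. The general statement was asserted by Brunel \cite{Brunel}. To the best of our knowledge that proof has not been accepted as complete, and the question has been regarded as open even for power bounded operators. The statement is false.

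\begin{teo}\label{teo_diverge}
For every $1\leq p<\infty$ there exist a positive operator $T$ on $[0,1]$ with
\[\sup_{1\leq q\leq\infty}\ \sup_{n\geq0}\ \norm{T^n}_{L^q\to L^q}<\infty\]
and a function $0\leq f\in L^p[0,1]$ such that $\sup_n\mathcal A_nf=\infty$ on a set of positive measure.
\end{teo}

The construction also answers a question about semigroups. Generators of positive contractive analytic semigroups on $L^p$ have maximal regularity, and it has been asked whether boundedness can replace contractivity (see \cite{Fackler1}). Fackler \cite{Fackler2} gave positive counterexamples on other UMD lattices. We know of no earlier one on an $L^p$ space.

\begin{teo}\label{teo_semigroup}
For every $1<p<\infty$, $p\neq2$, there is a positive bounded analytic $C_0$-semigroup on $\ell^p$ whose generator does not have maximal regularity.
\end{teo}

To prove Theorem~\ref{teo_main} we linearize $M_T$ and show that the resulting dual function is integrable to a power larger than $1$, by a level set iteration in the spirit of Gehring \cite{Gehring}. There are no cubes, so we record the itinerary of an orbit through three level sets and do the covering arguments in the time variable. The main new tool is Lemma~\ref{lema_potential}, which rests on a truncated recursion reminiscent of Hopf's maximal lemma. Lemma~\ref{lema_weak} adapts an argument of Mart\'in-Reyes \cite{MR} for one-sided weights. The counterexamples come from a depth-first search of a tree, combined with Neveu's device \cite{Neveu} of imitating a chain of projections by the powers of one operator.

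The paper is arranged as follows. In $\S$1 we fix the notation and normalize the problem, and $\S$2 contains three lemmas. Theorem~\ref{teo_main} and its corollary are proved in $\S$3. The counterexamples are in $\S$4, which can be read independently.

\section{Preliminaries and basic results}

By a \emph{positive operator} we mean a map $T$ on the measurable functions $X\to[0,\infty]$, modulo null sets, such that $T(\sum_ic_if_i)=\sum_ic_iTf_i$ for all countable sums with $c_i\geq0$. Every positive bounded operator on $L^p$, $p<\infty$, extends to such a map by monotone limits. By the Radon--Nikodym theorem there is a positive operator $T^*$ with $\int gTf\,d\mu=\int fT^*g\,d\mu$. We use $C$ for absolute constants, and pointwise inequalities are understood almost everywhere.

The adjoint of $f\mapsto T(fv)/v$ with respect to the measure $uv\,d\mu$ is $g\mapsto T^*(gu)/u$. It is therefore enough to prove Theorem~\ref{teo_main} when $u=v=1$. Writing $K_1=[u]$ and $K_\infty=[v]$, the hypotheses become
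\begin{equation}\label{hyp}
\sum_{i<n}T^i1\leq K_\infty n,\qquad \int_X\sum_{i<n}T^ih\,d\mu\leq K_1n\int_Xh\,d\mu\qquad(n\geq1,\ h\geq0).
\end{equation}
For $0<s<1$ the operator $sT$ also satisfies \eqref{hyp}, and summation by parts gives $\sum_i s^iT^i1\leq K_\infty/(1-s)$. Moreover $M_{sT}f$ increases to $M_Tf$ as $s\to1$. So in the proof of Theorem~\ref{teo_main} we may also assume that
\begin{equation}\label{finite}
\sum_{i\geq0}T^i1<\infty.
\end{equation}

\medskip

Fix a measurable partition $X=F\cup D\cup G$. A \emph{word} is a finite sequence $w=w_0w_1\dots w_n$ of the letters $F,D,G$, and $|w|=n+1$ is its length. Words and their initial and final segments are nonempty unless otherwise stated. We define
\[T_wh=\chi_{w_0}T\big(\chi_{w_1}T\big(\cdots T(\chi_{w_n}h)\big)\big).\]
Summing over all continuations, we have for $i\geq1$
\begin{equation}\label{words}
\sum_{|w|=i}T_wh=T^{i-1}h,\qquad \sum_{|w'|=i}T_{ww'}h=T_wT^ih.
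\end{equation}
A word is \emph{balanced} if exactly half of its letters are $F$. Put $a=31$ and
\[d(w)=\#\{i:w_i\neq F\}-a\,\#\{i:w_i=F\}.\]
For an integer $b\geq1$, we say that $w$ has \emph{order} $b$ if $d(w')\leq-b$ for some initial segment $w'$ of $w$, possibly $w$ itself. We shall use two examples.
\begin{enumerate}[(a)]
\item A word in which more than half of the letters are $F$ has order $1$.
\item If at least $m/16$ of the first $m$ letters of $w$ are $F$, then $w$ has order $m$, because $m-32\cdot m/16=-m$.
\end{enumerate}

The following is a form of the optional stopping theorem.

\begin{lema}\label{lema_stopping}
Let $Y_t\geq0$, $t=0,1,2,\dots$, satisfy $TY_{t+1}\leq Y_t$. Let $\mathcal W$ be a set of words none of which is an initial segment of another. Then
\[\sum_{w\in\mathcal W}T_wY_{|w|-1}\leq Y_0.\]
\end{lema}

\begin{proof}
By \eqref{words}, $\sum_{|e|=1}T_{we}Y_{|w|}\leq T_wY_{|w|-1}$. Let $\mathcal W_n$ consist of the words of $\mathcal W$ of length at most $n$, together with the words of length $n$ that have no initial segment in $\mathcal W$. Then $\sum_{w\in\mathcal W_n}T_wY_{|w|-1}$ is nonincreasing in $n$ and equals $Y_0$ for $n=1$.
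\end{proof}

\section{Previous lemmas}

The first lemma controls the orbits that spend a fixed proportion of their time in $F$, at all time scales simultaneously, by a single supermartingale of small integral.

\begin{lema}\label{lema_potential}
Assume \eqref{hyp} and \eqref{finite}. There exist functions $Y_t\geq0$, $t=0,1,2,\dots$, such that
\begin{enumerate}[\rm(i)]
\item $TY_{t+1}\leq Y_t$;
\item $\int_XY_0\,d\mu\leq CK_1\mu(F)$;
\item for all integers $b,N\geq1$ and $0\leq t\leq16b$,
\[Z_{b,N}:=\sum_{\substack{|w|\leq N\\ w\text{ of order }b}}T_w1\leq K_\infty N\,Y_t.\]
\end{enumerate}
\end{lema}

\begin{proof}
We first construct functions $S_b$, $b\in\Z$, with $S_b=1$ for $b\leq0$ and
\begin{equation}\label{recursion}
S_b=\min\{1,TU_b\},\qquad U_b:=\chi_FS_{b-a}+\chi_{X\setminus F}S_{b+1}\qquad(b\geq1).
\end{equation}
Start with $S_b=0$ for $b\geq1$ and iterate \eqref{recursion}. The iterates increase, and their limit is a solution. By induction, each iterate takes values in $[0,1]$, is nonincreasing in $b$, and is bounded by $\sum_{i\geq b/a}T^i1$ for $b\geq1$. The limit has the same properties. In particular, by \eqref{finite}, $S_b$ and $U_b$ tend to $0$ as $b\to\infty$.

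\smallskip
\emph{Step 1.} Fix $N_0$. We show by induction on $N\leq N_0$ that
\begin{equation}\label{step1}
Z_{b,N}\leq K_\infty N_0U_b\qquad\text{for all }b\geq1,
\end{equation}
starting from $Z_{b,0}=0$. Separating the first letter of each word gives
\[Z_{b,N}=\chi_FZ'_{b-a}+\chi_{X\setminus F}Z'_{b+1},\qquad
Z'_j=\begin{cases}\sum_{i<N}T^i1,&j\leq0,\\ TZ_{j,N-1},&j\geq1.\end{cases}\]
In both cases $Z'_j\leq\sum_{i<N}T^i1\leq K_\infty N_0$. For $j\geq1$ the induction hypothesis also gives $Z_j'\leq K_\infty N_0TU_j$. Hence $Z'_j\leq K_\infty N_0S_j$ for every $j$, and \eqref{step1} follows.

\smallskip
\emph{Step 2.} Let $\pi_j=S_j-S_{j+1}\geq0$. Then $\pi_j=0$ for $j<0$ and $\sum_j\pi_j=1$. For $b\geq1$, \eqref{recursion} gives
\[U_b-U_{b+1}=\sum_{|w|=1}T_w\pi_{b+d(w)},\qquad \pi_b\leq T(U_b-U_{b+1}),\]
the second relation because $\min\{1,\cdot\}$ is $1$-Lipschitz. Consequently
\begin{equation}\label{expand}
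T_w\pi_{b+d(w)}\leq\sum_{|e|=1}T_{we}\pi_{b+d(we)}\qquad\text{whenever }b+d(w)\geq1.
\end{equation}
For $\kappa\in[1/2,1]$, let $\mathcal W(b,\kappa)$ be the set of words $w$ such that $b+d(w)\leq\kappa|w|$ while no shorter initial segment of $w$ satisfies this inequality. We apply \eqref{expand} repeatedly to the words that have not yet entered $\mathcal W(b,\kappa)$. Those of length $n$ contribute at most $T^{n-1}1$, which tends to $0$ by \eqref{finite}. Therefore
\begin{equation}\label{stopped}
U_b-U_{b+1}\leq\sum_{w\in\mathcal W(b,\kappa)}T_w\pi_{b+d(w)}.
\end{equation}

Let $w\in\mathcal W(b,\kappa)$, $n=|w|$ and $j=b+d(w)$. Only the terms with $j\geq0$ matter. The quantity $b+d(w')-\kappa|w'|$ is positive for every shorter initial segment $w'$, including the empty one, and it does not decrease when a letter other than $F$ is appended. So the last letter of $w$ is $F$, and
\begin{equation}\label{kappa}
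j\leq\kappa n,\qquad \kappa(n-1)<j+a.
\end{equation}
It follows that
\begin{equation}\label{sizes}
j\leq n\leq2(j+a),\qquad b\leq j+an\leq(2a+1)(j+a).
\end{equation}
For fixed $w$ and $b$, the set of $\kappa\in[1/2,1]$ satisfying \eqref{kappa} has measure at most $2(a+1)/n$. This is trivial for $n=1$, and for $n\geq2$ it follows from
\[\frac{j+a}{n-1}-\frac jn=\frac{j+an}{n(n-1)}\leq\frac{a+1}{n-1}.\]
Since $j+a\leq(a+1)n$, this measure is at most $2(a+1)^2/(j+a)$.

Now average \eqref{stopped} over $\kappa\in[1/2,1]$, and add the resulting inequalities for $b,b+1,b+2,\dots$. A pair $(w,j)$ occurs in at most one of them. Using \eqref{sizes} and \eqref{words} we obtain, with $C_1=4(a+1)^2$,
\begin{equation}\label{step2}
U_b\leq C_1\sum_{\substack{j\geq0\\(2a+1)(j+a)\geq b}}\frac1{j+a}\sum_{i<2(j+a)}T^i(\chi_F\pi_j).
\end{equation}

\smallskip
\emph{Step 3.} Let $C_2=16(2a+1)+2$ and define
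\[Y_t=C_1\sum_{j\geq0}\frac1{j+a}\sum_{0\leq i<C_2(j+a)-t}T^i(\chi_F\pi_j).\]
Property (i) is clear. By \eqref{hyp},
\[\int_XY_0\,d\mu\leq C_1C_2K_1\sum_j\int_F\pi_j\,d\mu=C_1C_2K_1\mu(F),\]
which is (ii). If $t\leq16b$ and $b\leq(2a+1)(j+a)$, then $C_2(j+a)-t\geq2(j+a)$. So \eqref{step2} gives $U_b\leq Y_t$, and (iii) follows from \eqref{step1} with $N_0=N$.
\end{proof}

The next lemma is a one-sided weak type inequality on the set of words. We write $w^{(i)}$ for the word obtained by deleting the last $i$ letters of $w$, and we set $\beta(w^{(i)})=0$ if $i\geq|w|$.

\begin{lema}\label{lema_weak}
Let $P$ and $\beta$ be nonnegative finite functions on the set of words. Suppose that
\begin{equation}\label{P_hyp}
\sum_{0\leq|w'|<m}P(ww')\leq KmP(w)
\end{equation}
for every word $w$ and every integer $m\geq1$. Let $\mathcal B$ be the set of words $w$ such that $\sum_{i<m}\beta(w^{(i)})\geq m$ for some $m\geq1$. Then
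\[\sum_{w\in\mathcal B}P(w)\leq6K\sum_w\beta(w)P(w).\]
\end{lema}

\begin{proof}
Let $\ell(w)$ be the largest $m\geq0$ at which $\sum_{i<m}(\beta(w^{(i)})-1)$ attains its maximum, and put $\sigma(w)=\sum_{i<\ell(w)}\beta(w^{(i)})$. The maximum is nonnegative, so $\sigma(w)\geq\ell(w)$. Also $\ell(w)\leq|w|$.

Let $w\in\mathcal B$, so that $\ell(w)\geq1$. For $i<\ell(w)$ we have $\ell(w^{(i)})=\ell(w)-i$, and hence
\[\sigma(w^{(i)})=\sum_{i\leq i'<\ell(w)}\beta(w^{(i')})\in[1,\sigma(w)].\]
Let $I$ be the set of $i<\ell(w)$ with $\sigma(w^{(i)})\geq\sigma(w)/2$. By the last formula, $\sum_{i\in I}\beta(w^{(i)})\geq\sigma(w)/2$. Therefore
\[1\leq2\sum_{i\in I}\frac{\beta(w^{(i)})}{\sigma(w^{(i)})},\qquad\text{and}\qquad i<\sigma(w)\leq2\sigma(w^{(i)})\quad\text{for }i\in I.\]
Multiply by $P(w)$, sum over $w\in\mathcal B$ and group the terms according to $z=w^{(i)}$. By \eqref{P_hyp},
\[\sum_{w\in\mathcal B}P(w)\leq2\sum_{z:\,\sigma(z)\geq1}\frac{\beta(z)}{\sigma(z)}\sum_{0\leq|w'|<2\sigma(z)}P(zw')\leq6K\sum_z\beta(z)P(z).\qedhere\]
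\end{proof}

The last lemma is combinatorial. Let $z$ be a position of a word $w$ with $w_z\neq F$. Let $L(z)$ be the least $L$, if there is one, such that $w_z\dots w_{z+L}$ is balanced, and put
\[y(z)=z+L(z),\qquad m(z)=\lceil L(z)/16\rceil.\]
Necessarily $w_{y(z)}=F$. We call $z$ \emph{dense} if $L(z)$ exists, the $m(z)$ letters $w_{y(z)},\dots,w_{y(z)+m(z)-1}$ exist, and at least $m(z)/16$ of them are $F$. We call $z$ \emph{regular} if it is dense and $y(z)+2m(z)-1\leq|w|$.

\begin{lema}\label{lema_comb}
Let $w$ be a balanced word of length $N$ such that at least half of the letters of every final segment are $F$. Then $w$ has at least $N/4$ regular positions.
\end{lema}

\begin{proof}
There are $N/2$ positions $z$ with $w_z\neq F$, and by hypothesis $L(z)$ exists for each of them. The map $z\mapsto y(z)$ is injective. Indeed, if $z<z'$ and $y(z)=y(z')$, then $w_z\dots w_{z'-1}$ is balanced, contrary to the minimality of $L(z)$.

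Since $2m(z)-2<L(z)/8<N/8$, the inequality $y(z)+2m(z)-1>N$ implies $0\leq N-1-y(z)<N/8-1$. This happens for at most $N/8$ positions $z$.

For each remaining $z$ that is not dense, consider the interval of integers $[y(z),y(z)+m(z)-1]\subseteq[0,N-1]$. Some subfamily of these intervals has the same union and covers each point at most twice. Hence the union contains at most $2N/16$ letters $F$. As it contains the distinct positions $y(z)$, there are at most $N/8$ such $z$.
\end{proof}

\section{Proof of the main result}

We first deduce Theorem~\ref{teo_main} from two claims, which are proved afterwards.

\begin{proof}[Proof of Theorem~\ref{teo_main}]
Assume \eqref{hyp} and \eqref{finite}. Let $f\geq0$, $t>0$, and let $E\subseteq\{M_Tf>t\}$ have finite measure. For $x\in E$ let $n(x)$ be the least $n$ with $\mathcal A_nf(x)>t$. Define
\[g_i(x)=\frac{1}{n(x)}\,\chi_{\{x\in E:\,n(x)>i\}}(x),\qquad H=\sum_{i\geq0}(T^*)^ig_i.\]
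Then $g_0\geq g_1\geq\cdots$, and $\int hH\,d\mu=\int_E(\mathcal A_{n(x)}h)(x)\,d\mu(x)$ for $h\geq0$. In particular
\begin{equation}\label{H_basic}
t\mu(E)\leq\int_XfH\,d\mu,\qquad\int_XH\,d\mu\leq K_\infty\mu(E).
\end{equation}

Let $\Lambda\geq2$ be a number to be fixed below and let $\tau\geq\Lambda$. We use the partition
\[F=\{H>\tau\},\qquad D=\{\tau/\Lambda<H\leq\tau\},\qquad G=\{H\leq\tau/\Lambda\},\]
and assign to each word the mass
\[P(w)=\int_Xg_{|w|-1}\,T_w1\,d\mu.\]
By \eqref{words}, the total mass of the words ending in $F$ is $\int_FH\,d\mu$, and that of the words ending in $D$ is $\int_DH\,d\mu$. Since the $g_i$ decrease, \eqref{words} and \eqref{hyp} show that $P$ satisfies \eqref{P_hyp} with $K=K_\infty$.

We divide the words ending in $F$ into two classes. The class $\mathcal C_1$ consists of those with no balanced final segment, and $\mathcal C_2$ of all the others.

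\begin{afirmacion}\label{claim1}
$\displaystyle\sum_{w\in\mathcal C_1}P(w)\leq CK_1K_\infty\,\mu(F)$.
\end{afirmacion}

\begin{afirmacion}\label{claim2}
$\displaystyle\sum_{w\in\mathcal C_2}P(w)\leq24K_\infty\int_DH\,d\mu+CK_1K_\infty^2\,\frac\tau\Lambda\,\mu(F)$.
\end{afirmacion}

Since $\tau/\Lambda\geq1$ and $\tau\mu(F)\leq\int_FH\,d\mu$, the claims give an absolute constant $C_3\geq1$ such that
\[\int_FH\,d\mu\leq24K_\infty\int_DH\,d\mu+\frac{C_3K_1K_\infty^2}{\Lambda}\int_FH\,d\mu.\]
We choose $\Lambda=2C_3K_1K_\infty^2$. All these integrals are finite by \eqref{H_basic}, so $\int_FH\,d\mu\leq48K_\infty\int_DH\,d\mu$. Writing $\varphi(\tau)=\int_{\{H>\tau\}}H\,d\mu$ and $\theta=1/(48K_\infty)$, this says that
\[(1+\theta)\varphi(\tau)\leq\varphi(\tau/\Lambda),\qquad\tau\geq\Lambda.\]
By iteration, $\varphi(\Lambda^i)\leq(1+\theta)^{-i}K_\infty\mu(E)$ for all $i\geq0$.

If $C_0$ is large enough, the hypothesis on $r$ implies $r-1\geq4\theta^{-1}\log\Lambda$. The conjugate exponent $q=r'$ then satisfies $\Lambda^{q-1}\leq e^{\theta/4}\leq1+\theta/2$. Hence
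\[\int_XH^q\,d\mu\leq\int_{\{H\leq1\}}H\,d\mu+\sum_{i\geq0}\Lambda^{(i+1)(q-1)}\varphi(\Lambda^i)\leq CK_\infty^2\mu(E).\]
By \eqref{H_basic} and H\"older's inequality, $t\mu(E)\leq\norm{f}_r(CK_\infty^2\mu(E))^{1/q}$, that is,
\[\mu(E)\leq(CK_\infty^2)^{r-1}t^{-r}\norm{f}_r^r.\]
Taking the supremum over $E$ completes the proof.
\end{proof}

In the proofs of the claims, $Y_t$ are the functions given by Lemma~\ref{lema_potential}.

\begin{proof}[Proof of Claim~\ref{claim1}]
A word of $\mathcal C_1$ ends in $F$ and has no balanced final segment, so more than half of its letters are $F$. By example (a) it has order $1$. Lemma~\ref{lema_potential} then gives
\[\sum_{w\in\mathcal C_1}P(w)\leq\int_E\frac{Z_{1,n(x)}(x)}{n(x)}\,d\mu(x)\leq K_\infty\int_XY_0\,d\mu\leq CK_1K_\infty\mu(F).\qedhere\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim2}]
Let $\beta_D(w)=1$ if $w$ ends in $D$, and $\beta_D(w)=0$ otherwise. Let
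\[\beta_G(w)=\sum_z\frac1{m(z)},\]
where $z$ runs over the dense positions of $w$ such that $w_z=G$ and
\[m(z)\leq|w|-y(z)\leq2m(z)-1.\]

Take $w\in\mathcal C_2$ and let $N$ be the length of its shortest balanced final segment. This segment satisfies the hypotheses of Lemma~\ref{lema_comb}, so it has at least $N/4$ regular positions $z$. If $w_z=D$, the position $z$ contributes $1$ to $\beta_D(w^{(i)})$ for one value $i<N$. If $w_z=G$, it contributes $1/m(z)$ to $\beta_G(w^{(i)})$ for $m(z)$ values $i<N$. Thus
\[\sum_{i<N}4(\beta_D+\beta_G)(w^{(i)})\geq N,\]
and Lemma~\ref{lema_weak} yields
\begin{equation}\label{two_terms}
\sum_{w\in\mathcal C_2}P(w)\leq24K_\infty\int_DH\,d\mu+24K_\infty\sum_w\beta_G(w)P(w).
\end{equation}

It remains to estimate the last sum. Let $\mathcal W$ be the set of balanced words that begin with $G$ and have no shorter balanced initial segment. No word of $\mathcal W$ is an initial segment of another. A pair $(w,z)$ contributing to $\beta_G(w)$ is determined by the three pieces
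\[w'=w_0\dots w_{z-1},\qquad e=w_z\dots w_{y(z)},\qquad s=w_{y(z)}\dots w_{|w|-1}.\]
Here $w'$ is empty if $z=0$, and $e\in\mathcal W$ has length $L+1$, where $L=L(z)$. With $m=\lceil L/16\rceil$, the word $s$ has length less than $2m$ and, by example (b), order $m$. The last letter of $e$ is the first letter of $s$, so
\[T_w1=T_{w'}T\,T_e\,T_s1,\]
where the factor $T_{w'}T$ is absent if $z=0$.

Since $L\leq16m$, Lemma~\ref{lema_potential}(iii) gives, for fixed $e$,
\[\frac1m\sum_sT_s1\leq\frac{Z_{m,2m}}{m}\leq2K_\infty Y_{|e|-1}.\]
By Lemma~\ref{lema_stopping}, $\sum_{e\in\mathcal W}T_eY_{|e|-1}\leq\chi_GY_0$. Finally we use $g_{|w|-1}\leq g_z$ and sum over $w'$ by means of \eqref{words}. This gives
\begin{align*}
\sum_w\beta_G(w)P(w)&\leq2K_\infty\sum_{z\geq0}\int_Xg_z\,T^z(\chi_GY_0)\,d\mu\\
&=2K_\infty\int_GHY_0\,d\mu\leq CK_1K_\infty\,\frac\tau\Lambda\,\mu(F),
\end{align*}
by the definition of $G$ and Lemma~\ref{lema_potential}(ii). The claim now follows from \eqref{two_terms}.
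\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro_ergodic}]
The map $f\mapsto fv$ is an isometry of $L^p(uv)$ onto $L^p(uv^{1-p})$, so we may assume $u=v=1$ and \eqref{hyp}. The operator $M_T$ is bounded on $L^\infty$ and of weak type $(r,r)$ for some $r<p$. By the Marcinkiewicz theorem it is bounded on $L^p$.

From $T^j1\leq K_\infty(j+1)$ we get $T^n1\leq K_\infty(j+1)T^{n-j}1$ for $0\leq j\leq n$. Dividing by $j+1$ and summing in $j$ gives $\log(n+2)\,T^n1\leq K_\infty^2(n+1)$. The same argument applies to $T^*$. Hence $\norm{T^n}=o(n)$ on $L^\infty$, on $L^1$, and so on $L^p$. By the mean ergodic theorem for Ces\`aro bounded operators on reflexive spaces \cite[\S2.1]{Krengel}, the functions $h_0+(h-Th)$ with $Th_0=h_0\in L^p$ and $h\in L^p\cap L^\infty$ are dense in $L^p$. For such a function the averages equal $h_0+(h-T^nh)/n$ and converge uniformly. The maximal inequality extends the almost everywhere convergence to all of $L^p$.
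\end{proof}

\section{Proof of the negative results}

Fix integers $\nu\geq2$, $h\geq1$ and a number $0<\rho<1$. Let $\mathcal T_h$ be the rooted tree of height $h$ in which every vertex that is not a leaf has $\nu$ children. We denote the root by $o$ and the depth of a vertex $x$ by $|x|$, and we use the measure $\mu(x)=2^{-|x|}$. The $\nu^h$ leaves have total measure $(\nu/2)^h$. Let $\delta_x$ be the characteristic function of $\{x\}$.

List the vertices as $x_1=o,x_2,\dots,x_N$ in depth-first order, so that each vertex is immediately followed by all of its descendants. Let $Q_i$ be the linear map with
\[Q_i\delta_{x_i}=\rho\sum_{y\text{ child of }x_i}\delta_y,\qquad Q_i\delta_x=\delta_x\quad(x\neq x_i).\]
Put $P_0=I$ and $P_k=Q_k\cdots Q_1$. These operators are positive.

\begin{lema}\label{lema_projections}
For $0\leq j,k\leq N$ we have $P_jP_k=P_{\max\{j,k\}}$ and
\[\norm{P_k}_{L^1(\mu)\to L^1(\mu)}\leq\nu,\qquad\norm{P_k}_{L^\infty\to L^\infty}\leq\frac1{1-\rho}.\]
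If $x_{k+1}$ is a leaf, then $P_k\delta_o(x_{k+1})=\rho^h$.
\end{lema}

\begin{proof}
Let $V_k=\{x_1,\dots,x_k\}$, and let $\partial_k$ be the set of vertices outside $V_k$ whose parent is in $V_k$. For $k\geq1$, the set $\partial_{k+1}$ is obtained from $\partial_k$ by replacing $x_{k+1}$ with its children. By induction on $k$, we have $P_k\delta_x=\delta_x$ for $x\notin V_k$, and
\[P_k\delta_x=\sum_{\substack{y\in\partial_k\\ y\text{ descendant of }x}}\rho^{|y|-|x|}\delta_y\qquad\text{for }x\in V_k.\]
This gives the last assertion. It also gives $P_k1\leq\sum_{i\geq0}\rho^i$, since a vertex has only one ancestor at each smaller depth.

Every $P_kf$ vanishes on $V_k$, so it is fixed by $Q_1,\dots,Q_k$. For $j\leq k$ it follows that $P_jP_k=P_k$ and $P_kP_j=Q_k\cdots Q_{j+1}P_jP_j=P_k$.

By the choice of the order, the parent of a vertex of $\partial_k$ is $x_k$ or an ancestor of $x_k$. Thus $\partial_k$ has at most $\nu$ vertices at each depth, and for $x\in V_k$
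\[\int P_k\delta_x\,d\mu\leq\nu\mu(x)\sum_{i\geq1}2^{-i}=\nu\mu(x).\qedhere\]
\end{proof}

Let $\lambda_k=16^{-k}$ for $0\leq k\leq N$ and $\lambda_{N+1}=0$, and define
\[R_h=\sum_{k=0}^N(\lambda_k-\lambda_{k+1})P_k.\]

\begin{lema}\label{lema_R}
For $n\geq1$,
\begin{equation}\label{powers}
R_h^n=\sum_{k=0}^N\big((1-\lambda_{k+1})^n-(1-\lambda_k)^n\big)P_k.
\end{equation}
All powers of $R_h$ have norm at most $\nu$ on $L^1(\mu)$ and at most $1/(1-\rho)$ on $L^\infty$. Moreover, $M_{R_h}\delta_o\geq\rho^h/4$ on the leaves.
\end{lema}

\begin{proof}
We have $R_h=\mathbb E\,P_\xi$ for a random index with $\mathbb P(\xi\leq k)=1-\lambda_{k+1}$. By Lemma~\ref{lema_projections}, $R_h^n=\mathbb E\,P_{\max\{\xi_1,\dots,\xi_n\}}$ for independent copies $\xi_i$ of $\xi$. This is \eqref{powers}. It exhibits $R_h^n$ as a convex combination of the $P_k$, which gives the norm bounds.

If $k<N$ and $2\cdot16^k\leq n<4\cdot16^k$, the coefficient of $P_k$ in \eqref{powers} is at least $3/4-e^{-2}>1/2$. So the average of the first $4\cdot16^k$ powers of $R_h$ is at least $P_k/4$. Now apply the last assertion of Lemma~\ref{lema_projections}.
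\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo_diverge}]
Take $\nu=4$ and $2^{-1/p}<\rho<1$. Let $X$ be the disjoint union of $J=[0,1)$, with Lebesgue measure, and the trees $\mathcal T_h$, $h\geq1$, where $\mathcal T_h$ carries the measure $h^{-2}2^{-h}\mu$. This is a finite measure space. Let $R=\bigoplus_hR_h$ act on the union of the trees.

For each $h$, divide $J$ into $4^h$ equal intervals $J_y$ indexed by the leaves $y$ of $\mathcal T_h$, and set
\[Bf=\sum_{h\geq1}h^{-2}\sum_{y\text{ leaf of }\mathcal T_h}f(y)\chi_{J_y}.\]
A leaf of $\mathcal T_h$ has measure $h^{-2}4^{-h}$, so $B$ has norm at most $1$ on $L^1$ and at most $2$ on $L^\infty$. Define $Tf=Rf$ on the trees and $Tf=BRf$ on $J$. For $n\geq1$, the function $T^nf$ equals $R^nf$ on the trees and $BR^nf$ on $J$. By Lemma~\ref{lema_R}, $T$ is power bounded on $L^1$ and $L^\infty$, and by interpolation it is power bounded on every $L^q$, uniformly in $q$.

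Let $f=2^{h/p}$ at the root of $\mathcal T_h$ for each $h$, and $f=0$ elsewhere. Then $\norm{f}_p^p=\sum_hh^{-2}<\infty$. Since $f=Bf=0$ on $J$, Lemma~\ref{lema_R} gives for every $x\in J$ and every $h$
\[\sup_n\mathcal A_nf(x)\geq\frac{(2^{1/p}\rho)^h}{4h^2}.\]
The right-hand side tends to infinity with $h$.

To move the example to $[0,1]$, normalize the measure, replace each atom by an interval of the same measure, and let $T$ act on a function after averaging it over each of these intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo_sharp}]
Take $\nu=\lfloor K_1\rfloor-1$ and $\rho=1-1/(K_\infty-1)$, and fix $h$. Write $R_hf(y)=\sum_xR_h(y,x)f(x)$. The off-diagonal entry $R_h(y,x)$ vanishes unless $x$ is an ancestor of $y$, and $R_h(x_i,x_i)=1-\lambda_i<1$. In particular, $R_h$ has spectral radius less than $1$.

For $\eta>0$ let $T_h$ be the symmetric matrix with
\[T_h(y,x)=T_h(x,y)=\eta^{|y|-|x|}R_h(y,x)\qquad\text{if $x=y$ or $x$ is an ancestor of $y$,}\]
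and with all other entries zero. Its row sums are at most $1$ if $\eta$ is small. Put $v(x)=\eta^{|x|}$ and $u(x)=\mu(x)/v(x)$. The operator $\widetilde Rf=T_h(fv)/v$ is the sum of $R_h$ and a matrix with nonnegative entries of size $O(\eta^2)$.

By Lemma~\ref{lema_R}, the powers of $R_h$ have norm at most $K_1-1$ on $L^1(\mu)$ and at most $K_\infty-1$ on $L^\infty$. Some power $R_h^{n_0}$ has norm less than $1$ on both spaces. For small $\eta$, then, $\widetilde R^{n_0}$ is a contraction on both spaces, and the lower powers of $\widetilde R$ have norms at most $K_1$ and $K_\infty$, respectively. So all powers of $\widetilde R$ obey these bounds. Since $T_h$ is symmetric, this means that $T_h^nu\leq K_1u$ and $T_h^nv\leq K_\infty v$.

Let $T=\bigoplus_hT_h$ on the disjoint union of the trees, with $\eta$ depending on $h$. Apply \eqref{mixed} with $t=\rho^h/8$ to the function $\delta_o$ of the tree $\mathcal T_h$. Since $\widetilde R\geq R_h$ and $uv=\mu$, Lemma~\ref{lema_R} gives
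\[(\nu/2)^h\leq C\,\Phi(8\rho^{-h})\qquad\text{for every }h\geq1.\]
As $\Phi$ is increasing, $\Phi(t)\geq c\,t^{\gamma}$ for large $t$, where $\gamma=\log(\nu/2)/\log(1/\rho)$. Finally $\gamma\geq r_0$, because $\nu\geq K_1-2$ and $\log(1/\rho)\leq1/(K_\infty-2)$.
\end{proof}

For the last proof we need a theorem of Weis \cite{Weis}. If $-A$ generates a bounded analytic semigroup on $L^p$, $1<p<\infty$, and $A$ has maximal regularity, then $\{e^{-tA}:0<t\leq1\}$ is $R$-bounded. On $L^p$ this means that
\begin{equation}\label{Rbound}
\Big\|\Big(\sum_k|e^{-t_kA}f_k|^2\Big)^{1/2}\Big\|_p\leq C_A\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\end{equation}
for all finite families $f_k\in L^p$ and $t_k\in(0,1]$.

\begin{proof}[Proof of Theorem~\ref{teo_semigroup}]
Inequality \eqref{Rbound} passes to the adjoint semigroup on $L^{p'}$, so it is enough to violate it for $p<2$. Take $\rho=1/2$ and $\nu$ so large that $\nu^{1/p-1/2}>4$. By \eqref{powers},
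\[e^{-z(I-R_h)}=e^{-z}P_0+\sum_{k=0}^N\big(e^{-z\lambda_{k+1}}-e^{-z\lambda_k}\big)P_k.\]
For $z>0$ all the coefficients are nonnegative. For $\operatorname{Re}z>0$ their absolute values add up to at most $1+|z|/\operatorname{Re}z$.

Let $c_h=2\cdot16^{N}$, where $N$ is the number of vertices of $\mathcal T_h$, and let $A=\bigoplus_hc_h(I-R_h)$. By Lemma~\ref{lema_projections}, $-A$ generates a positive bounded analytic $C_0$-semigroup on the $\ell^p$-sum of the spaces $L^p(\mathcal T_h,\mu)$. This sum is isometric to $\ell^p$ as a Banach lattice.

Fix $h$. For each of the $\nu^h$ indices $k$ such that $x_{k+1}$ is a leaf of $\mathcal T_h$, let $f_k=\delta_o$ and $t_k=2\cdot16^k/c_h$. On $\mathcal T_h$ we have $e^{-t_kA}\geq(e^{-1/8}-e^{-2})P_k\geq P_k/2$. So the left-hand side of \eqref{Rbound} is at least $\frac12\,2^{-h}(\nu/2)^{h/p}$, while the right-hand side equals $C_A\nu^{h/2}$. This forces $2C_A\geq(\nu^{1/p-1/2}/4)^h$ for every $h$, which is impossible.
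\end{proof}

\end{document}
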